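\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheoremstyle{dashed}{3pt}{3pt}{\itshape}{}{\sffamily\bfseries}{ --}{0.5em}{}
\theoremstyle{dashed}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\renewcommand{\qedsymbol}{$\rhd$}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\sfD}{\mathsf{D}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\rmd}{\mathrm{d}}

\begin{document}

\begin{center}
{\LARGE\sffamily The phase transition of $\Phi^4_3$ is sharp and continuous}
\end{center}
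\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
\begin{minipage}{0.8\textwidth}
\scriptsize \textbf{\textsf{Abstract.}} The $\Phi^4_3$ quantum field has a mass gap when its mass parameter is large, and it is magnetized when that parameter is very negative. We prove that a single critical value separates the two regimes and that the transition is of second order: the spontaneous magnetization vanishes at the critical point, at least as fast as a power. At that point the infinite volume limit is unique, mixing and massless. The main step is a bound on the critical isotherm of the lattice approximations which does not deteriorate as the mesh goes to $0$.
\end{minipage}
\end{center}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

The $\Phi^4_3$ measure, formally proportional to
$$
\exp\Big(-\int \tfrac12|\nabla\phi|^2+\tfrac{\mu}{2}\phi^2+\tfrac14\phi^4\Big)\,\rmd\phi,
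$$
is the basic example of an interacting quantum field in dimension $3$. Its small scale structure is now well understood. It was constructed by Glimm \& Jaffe \cite{GJ}, then again by stochastic quantization \cite{Hairer,GH}, and Bailleul, Dang, Ferdinand \& T\^o \cite{BDFT,BDFT2} have carried the construction to all closed Riemannian $3$-manifolds. Much less is known when the volume goes to infinity, although the model is meant to describe a critical point. There is a mass gap for large $\mu$ \cite{FO,BFS83} and a spontaneous magnetization for very negative $\mu$ \cite{FSS,CGW}. In between, these results leave room for two pathologies. There could be an interval of parameters with neither a gap nor a magnetization, and the magnetization could jump. We rule out both.

\medskip

{\it {\Large\S}1 -- The measure and its order parameter.} Let $\eps=2^{-n}$, let $\bbL=\eps\mathbb{Z}^3$, and let $\bbT_L=\bbL/L\mathbb{Z}^3$ for an integer $L$. On these lattices $\int$ stands for $\eps^3\sum$, and $\nabla,\Delta$ are the usual finite differences. With $C_\eps=(1-\Delta)^{-1}$ on $\bbL$, the mass counterterm is
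$$
\sfc_\eps=-3C_\eps(0)+6\int C_\eps^3 .
$$
The lattice measure with mass parameter $\mu\in\bbR$ and magnetic field $h$ has density proportional to
\begin{equation}\label{EqLattice}
\exp\Big(-\int \tfrac12|\nabla\phi|^2+\tfrac12(\mu+\sfc_\eps)\phi^2+\tfrac14\phi^4-h\phi\Big).
\end{equation}
Any other positive coupling constant reduces to this one by scaling. For fixed $L$ and $h=0$, the measure on $\bbT_L$ converges weakly as $\eps\to0$ to the $\Phi^4_3$ measure of the flat torus of side $L$; see \cite{HM} and \cite[Theorem 2.2]{HS}. By the Gaussian inequalities of \cite{Newman75}, exponential moments converge as well, so the case $h\neq0$ follows. Denote the limit by $\nu_L^{\mu,h}$. The magnetization, the spontaneous magnetization and the susceptibility of the continuum theory are
$$
\mcM(\mu,h)=\limsup_{L\to\infty}\frac{\nu_L^{\mu,h}[\phi(1)]}{L^3},\qquad \mcM^*(\mu)=\lim_{h\downarrow0}\mcM(\mu,h),\qquad \mcX(\mu)=\limsup_{L\to\infty}\frac{\nu_L^{\mu,0}[\phi(1)^2]}{L^3}.
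$$
They are non-increasing functions of $\mu$.

\medskip

{\it {\Large\S}2 -- The phase diagram.} Throughout, $a=10^{-4}$.

\begin{thm}\label{ThmMain}
There are $\mu_c\in\bbR$ and positive constants $c,C,\delta_0$ such that, for $\delta,h\in(0,\delta_0]$,
\begin{align}
\delta^{-1}&\leqslant \mcX(\mu_c+\delta)\leqslant C\delta^{-2}, \label{EqMainChi}\\
c\,h^{1/3}&\leqslant \mcM(\mu_c,h)\leqslant Ch^{a}, \label{EqMainIsotherm}\\
c\,\delta^{1/2}&\leqslant \mcM^*(\mu_c-\delta)\leqslant C\delta^{a}. \label{EqMainSpontaneous}
\end{align}
In particular $\mcM^*(\mu)>0$ if and only if $\mu<\mu_c$, and $\mcM^*$ is continuous at $\mu_c$.
\end{thm}

A second order transition should also mean that there is only one critical theory, whichever way one approaches it. Convergence in the next statement is that of all Schwinger functions, and it implies convergence of the finite dimensional marginals.

\begin{thm}\label{ThmCritical}
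For $\mu\geqslant\mu_c$, the measures $\nu_L^{\mu,0}$ converge as $L\to\infty$ to a translation invariant, mixing measure $\nu^\mu$ on $\mathcal{D}'(\bbR^3)$, whose two-point function is at most $C/|x|$. This function decays exponentially if $\mu>\mu_c$ and is not integrable if $\mu=\mu_c$. Moreover
$$
\nu_{L_n}^{\mu_n,h_n}\longrightarrow\nu^{\mu_c}
$$
for every sequence such that $(\mu_n,h_n)\to(\mu_c,0)$ and $L_n\to\infty$, with no condition on the relative speeds or on the sign of $\mu_n-\mu_c$.
\end{thm}

The measure $\nu^{\mu_c}$ is not Gaussian, since the quartic tails of \cite[Theorem 1.1]{HS} are uniform in $L$. We make no claim on its rotation invariance, nor on the continuity of $\mcM^*$ below $\mu_c$. The exponent $a$ is far from optimal.

\medskip

{\it {\Large\S}3 -- A bound uniform in the mesh.} Let $M$ and $\chi$ be the magnetization and the zero field susceptibility of \eqref{EqLattice} on $\bbL$, and set $\mu_c^\eps=\inf\{\mu:\chi<\infty\}$. The heart of the matter is the following estimate.

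\begin{thm}\label{ThmUniform}
There are $c,C>0$ such that $M(\mu,h)\leqslant C(h+\eps)^a$ for all $\mu>\mu_c^\eps$ and $h>0$ with $h+\eps\leqslant c$.
\end{thm}

Here is the mechanism. In the random walk representation, $M/h$ is the total weight of all walks from the origin. The weight of a walk is its weight in zero field times a factor $e^{-\mcE}$. The exponent $\mcE$ is an integral, along the walk, of the excess energy
$$
T=\langle\phi^2\rangle_h-\langle\phi^2\rangle_0,
$$
computed in a model where the walk acts as an additional mass. We prove two things. First, $T$ is at least a power of $M$, even in the presence of a rough mass, provided the Newtonian potential of that mass is small. Second, all but a negligible weight of long walks carry a measure with large total mass and small Newtonian potential. The walks that go further than a power of $1/M$ are thus killed, so $M/h$ is at most a power of $1/M$.

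\medskip

The paper is organised as follows. Section \ref{SectionWalks} lists the results we import and sets up the random walk representation. The excess energy is studied in Section \ref{SectionEnergy}, and Theorem \ref{ThmUniform} is proved in Section \ref{SectionKilling}. In Section \ref{SectionContinuum} we exchange the ultraviolet and infinite volume limits and prove Theorems \ref{ThmMain} and \ref{ThmCritical}. Appendix \ref{Appendix} puts two of the imported results in the form in which we use them.

\subsubsection*{Related works}

\begin{itemize}
\item In the continuum, McBryan \& Rosen \cite{MR} showed that the mass gap closes continuously as $\mu$ decreases. This does not say what happens at and below the value where it closes. Bauerschmidt \& Dagallier \cite{BD} proved a log-Sobolev inequality, uniform in the volume, whenever the susceptibility is bounded. Theorem \ref{ThmMain} shows that this regime extends exactly to the onset of the magnetization.

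\item On a fixed lattice, sharpness is due to Aizenman, Barsky \& Fern\'andez \cite{ABF}. Continuity is due to Aizenman, Duminil-Copin \& Sidoravicius \cite{ADS} for the Ising model, and to Gunaratnam, Panagiotis, Panis \& Severo \cite{GPPS} for $\varphi^4$. These two proofs use the uniqueness of an infinite cluster and local modifications at the lattice scale. They give no modulus of continuity uniform in the mesh, and continuous functions may converge to a jump. A polynomial one-arm bound for the lattice Ising model is the subject of the recent preprint \cite{OneArm}, which we do not use.

\item The estimate \eqref{EqMainChi} and the lower bounds in \eqref{EqMainIsotherm} and \eqref{EqMainSpontaneous} adapt the lattice arguments of \cite{AG,ABF}. What is new is Theorem \ref{ThmUniform}, with the upper bounds and the uniqueness statement that follow from it. The idea of comparing a magnetized state with the free state through their energies goes back to Lebowitz \cite{Lebowitz}. Inequality \eqref{EqAG} below is a version of an inequality of Aizenman \& Graham \cite{AG}. Second moment computations with the switching lemma are in the spirit of \cite{Aizenman,ADC}.
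\end{itemize}

\medskip

\noindent\textit{Notation -- We write $|x|_\eps=\max(|x|,\eps)$, and $B(x,\rho)$ for the Euclidean ball. Unless stated otherwise, the positive constants $c,C$ are absolute and may change from line to line. The mesh $\eps$ is always smaller than an absolute constant.}

\section{Lattice fields and random walks}\label{SectionWalks}

We first fix notations and state the known results that we need. We then recall the random walk representation and draw from it an estimate on walks that move too fast.

\subsection{Imported results}

A \emph{domain} $\sfD$ is a torus $\bbT_L$, a finite subset of $\bbL$ with $\phi=0$ outside, or $\bbL$ itself. Correlations on $\bbL$ are the increasing limits of those in finite subsets. A \emph{potential} is a function $V\geqslant0$ on $\sfD$. For $h\geqslant0$ we denote by $\langle\cdot\rangle_{V,h}$ the measure \eqref{EqLattice} with $\mu+V(x)$ in place of $\mu$, and we set
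$$
G_V(x,y)=\langle\phi_x\phi_y\rangle_{V,0},\qquad m_V(x)=\langle\phi_x\rangle_{V,h},\qquad T_V(x,y)=\langle\phi_x\phi_y\rangle_{V,h}-G_V(x,y).
$$
We write $T_V(x)=T_V(x,x)$ and drop the index when $V=0$. For a constant potential $\delta$, we put $\chi_\delta=\sup_x\int G_\delta(x,y)\rmd y$. Also $M=\sup_xm(x)$.

\smallskip

\textsf{(I1)} \emph{Griffiths and GHS inequalities} \cite{SG,FFS}. Correlations are non-negative. They increase with $h$ and with the domain, and decrease with $V$. Those of a torus dominate those of a Dirichlet set contained in it. Third cumulants are non-positive, and $0\leqslant\langle\phi_x;\phi_y\rangle_{V,h}\leqslant G_V(x,y)$. Hence
\begin{equation}\label{EqTBounds}
\big(m_V(x)m_V(y)-G_V(x,y)\big)_+\leqslant T_V(x,y)\leqslant m_V(x)m_V(y).
\end{equation}

\textsf{(I2)} \emph{Infrared bound} \cite{FSS,Sokal}. On $\bbL$, for $\mu>\mu_c^\eps$, one has $G(x,y)\leqslant C/|x-y|_\eps$.

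\smallskip

\textsf{(I3)} \emph{Weak coupling} \cite{BFS83}. There is $\mu_0>0$ such that, on $\bbL$, for $\eps\leqslant r\leqslant1$ and $\mu=\mu_0r^{-2}$,
$$
G(x,y)\leqslant Ce^{-c|x-y|/r}/|x-y|_\eps .
$$
Moreover $\chi(\mu_0)\geqslant c$.

\smallskip

\textsf{(I4)} \emph{Differential inequalities} \cite{ABF}. On $\bbT_L$,
$$
M\leqslant h\,\partial_hM-CM^2\partial_\mu M,\qquad 0\leqslant-\partial_\mu M\leqslant M\,\partial_hM .
$$

\subsection{The random walk representation}

Let $\mathbb{E}_x$ be the law of the continuous time walk with generator $\Delta$, killed outside $\sfD$. Define measures on trajectories of finite duration by
$$
\bW^{xy}[F]=\eps^{-3}\int_0^\infty\mathbb{E}_x\big[F(\omega_{[0,t]}){\bf 1}_{\omega_t=y}\big]\rmd t,\qquad \bW^x=\int\bW^{xy}\rmd y .
$$
A walk $\omega$ has duration $|\omega|$ and occupation density $\ell$, so that $\int f\ell=\int_0^{|\omega|}f(\omega_s)\rmd s$. Its weight is
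$$
w_{V,h}(\ell)=\exp\Big(-\int(\mu+\sfc_\eps+V)\ell-\int\ell^2\Big)\,\Big\langle e^{-\int\ell\phi^2}\Big\rangle_{V,h}.
$$
The representation of Brydges, Fr\"ohlich \& Spencer \cite{BFS82,FFS} reads, in a finite domain,
\begin{equation}\label{EqBFS}
G_V(x,y)=\bW^{xy}[w_{V,0}],\qquad m_V(x)=h\,\bW^x[w_{V,h}].
\end{equation}
More generally, $\langle\phi_{x_1}\cdots\phi_{x_n}\rangle_{V,h}$ is a sum over the partial pairings of the points. Each pair carries a walk with measure $\bW^{x_ix_j}$, each unpaired point carries a walk with measure $h\bW^{x_i}$, and the joint weight is $w_{V,h}$ of the sum of the occupation densities. One has
\begin{equation}\label{EqWeights}
w_{V,h}(\ell+\ell')=w_{V,h}(\ell)\,w_{V+2\ell,h}(\ell'),\qquad e^{-\int U\ell}\,w_{V,h}\leqslant w_{V+U,h},\qquad w_{V,h}\leqslant w_{V,0}
\end{equation}
for every potential $U$, and the weight of a walk increases when the domain shrinks around it. The identity is algebraic. The inequalities follow from \textsf{(I1)}, because $\log\langle e^{-\int\ell\phi^2}\rangle_{V,h}=-\int_0^1\langle\int\ell\phi^2\rangle_{V+2s\ell,h}\,\rmd s$. Put
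$$
K=\sup_x\bW^x[w_{0,h}].
$$
This equals $M/h$ if $h>0$, and $\chi$ if $h=0$. It bounds $\bW^x[w_{V,h}]$ for every potential $V$.

Cut a walk at times $s_1<\dots<s_k$ and integrate these times against Lebesgue measure. By the Markov property, the pieces have measure $\bW^{xz_1}\otimes\cdots\otimes\bW^{z_ky}$, integrated over the cut points $z_i$. By \eqref{EqWeights}, each piece has the weight $w_{V',h}$, for a potential $V'\geqslant V$ that depends only on the earlier pieces. We can therefore integrate the pieces from the last to the first, and bound each of them by \eqref{EqBFS} and \textsf{(I1)}. We call this the \emph{chain rule}. It applies equally to several walks, taken in any order. Cutting at a jump, instead of a Lebesgue time, costs a factor $\eps^{-2}$, and the next piece starts from a neighbour of the cut point.

For instance, the chain rule gives
\begin{equation}\label{EqDuration}
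\bW^x\big[w_{0,h}\,|\omega|^k\big]\leqslant k!\,K^{k+1}.
\end{equation}
For fixed $\eps$, the weights are bounded on walks of bounded duration. So \eqref{EqDuration} allows to pass to the limit, and the representation holds on $\bbL$ whenever $K<\infty$.

\begin{lemm}\label{LemComparison}
The function $1/K$ is $1$-Lipschitz in $\mu$. For potentials $U,V$ and a constant $\delta\geqslant0$,
\begin{align}
m_V(x)&\leqslant m_{V+U}(x)+\int G(x,z)U(z)\,m_{V+U}(z)\,\rmd z,\label{EqLast}\\
m_V(x)&\leqslant h\chi_\delta+\delta\int G_\delta(x,z)\,m_V(z)\,\rmd z,\label{EqFirst}\\
G_U(x,y)&\geqslant G_\delta(x,y)-\int G_\delta(x,z)U(z)G_\delta(z,y)\,\rmd z,\label{EqGreen}\\
T(x,y)-T_U(x,y)&\leqslant\int\Big(G(x,z)G(z,y)+M^2G(x,z)+M^2G(y,z)\Big)U(z)\,\rmd z.\label{EqLipschitz}
\end{align}
\end{lemm}

\begin{proof}
It suffices to work in a finite domain. By \eqref{EqWeights}, $w_{V,h}-w_{V+U,h}\leqslant w_{V,h}(1-e^{-\int U\ell})$. To get \eqref{EqLast}, write
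$$
1-e^{-\int U\ell}=\int_0^{|\omega|}U(\omega_s)\,e^{-\int_s^{|\omega|}U(\omega_u)\rmd u}\,\rmd s
$$
and cut at time $s$. To get \eqref{EqFirst}, write $1-e^{-\delta|\omega|}=\int_0^{|\omega|}\delta e^{-\delta s}\rmd s$, cut at time $s$, and note that $m_{V+\delta}\leqslant h\chi_\delta$. The same decomposition gives $K(\mu)\leqslant K(\mu+\delta)(1+\delta K(\mu))$, which is the Lipschitz bound.

For \eqref{EqGreen}, use $G_U\geqslant G_{U+\delta}$ and $1-e^{-\int U\ell}\leqslant\int U\ell$. Last, the left hand side of \eqref{EqLipschitz} is at most $\langle\phi_x\phi_y\rangle_{0,h}-\langle\phi_x\phi_y\rangle_{U,h}$. The same linear bound, applied to the two partial pairings of $\{x,y\}$, gives the result.
\end{proof}

\subsection{Fast walks}

Say that a walk is \emph{$D$-fast at $z$} if $\omega_s=z$ and $|\omega_{s'}-z|\geqslant D$ for some times $s<s'\leqslant s+1$. In the next lemma the constants depend on a number $\mu_1>0$, which will be given an absolute value after Proposition \ref{PropSusceptibility}.

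\begin{lemm}\label{LemFast}
Let $\mu\geqslant-\mu_1$ and $D\geqslant4$.
\begin{enumerate}
\item On $\bbL$, or on a torus of side at least $10D$, the walks that are $D$-fast somewhere have $w_{0,h}\bW^x$-mass at most $CK^2e^{-cD}$.
\item On $\bbL$, for $\mu>\mu_c^\eps$ and $R\geqslant D$, the walks that are $D$-fast at some point of $B(0,R)$ have $w_{0,0}\bW^{0y}$-mass at most $CRe^{-cD}$, for every $y$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\eps\leqslant r\leqslant1$. Consider the walks from $z$ to $z'$ that have duration at most $r^2$ and stay in $B(z,4D)$. Replace the domain by that ball, and use \eqref{EqWeights} with the constant $U=(\mu_0r^{-2}-\mu)_+$. By \textsf{(I3)}, their total weight in any potential is at most
\begin{equation}\label{EqShort}
Ce^{-c|z-z'|/r}/|z-z'|_\eps .
\end{equation}

Take now a fast walk, and stop the interval $[s,s']$ at the first time the displacement reaches $D$. Let $r_j=16^{-j}$, and let $j^*$ be the last index with $r_j\geqslant\eps$. Say that a subinterval of $[s,s']$ has level $j$ if its length is at most $r_j^2$ and the displacement between its ends is at least $4^{-j}D$. Let $j\leqslant j^*$ be the largest level that occurs, say on $[t,t']$.

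If $j<j^*$, no subinterval has level $j+1$. So $t'-t>r_{j+1}^2$, and for all $u\in[t,t+r_{j+1}^2]$ and $u'\in[t'-r_{j+1}^2,t']$ we have $u<u'$ and $|\omega_{u'}-\omega_u|\geqslant4^{-j}D/2$. We cut at $u$ and $u'$ and average over these times, at the cost of a factor $r_{j+1}^{-4}$. If $j=j^*$, we cut at the first and the last jump in $[t,t']$. This costs $C\eps^{-4}\leqslant Cr_j^{-4}$, and the displacement between the cuts is again at least $4^{-j}D/2$.

In both cases \eqref{EqShort} applies to the middle piece with $r=r_j$. Summing over $j$, the middle piece is bounded by a kernel $J(z'-z)$ with
$$
\int J\leqslant C\sum_{j\geqslant0}r_j^{-4}e^{-c4^jD}\leqslant Ce^{-cD}.
$$
In case (1), each of the two other pieces contributes at most $K$. In case (2), they contribute at most $\sup_e\int_{B(0,4R)}G(0,z)G(z+e,y)\rmd z\leqslant CR$, by \textsf{(I2)}.
\end{proof}

\section{The excess energy of a magnetized state}\label{SectionEnergy}

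By \eqref{EqTBounds} and the infrared bound, $T(x,y)$ is of order $M^2$ when $x$ and $y$ are far apart. The goal of this section is to bring the two points together, at a cost that is polynomial in $M$ and independent of the mesh. Random currents provide the positivity that is needed.

\subsection{A random potential and a Harnack inequality}

\begin{prop}\label{PropCurrents}
Let $\sfD$ be finite, $h>0$ and $x\in\sfD$. For every potential $V$ there is a positive measure $\pi$ on potentials $W$, of total mass $m_V(x)$, such that for all $y$
\begin{align}
\pi\big[m_{V+W}(y)\big]&=T_V(x,y),\label{EqPi1}\\
\pi\big[W(y)\big]&\leqslant3\,G_V(x,y)\,m_V(y),\label{EqPi2}\\
\pi\big[W(y)\,m_{V+W}(y)\big]&\leqslant3\,G_V(x,y)\,T_V(y).\label{EqPi3}
\end{align}
Moreover, for every $B\subset\sfD$,
\begin{equation}\label{EqHarnack}
\Big(\int_BG_V(x,y)m_V(y)\,\rmd y\Big)^2\leqslant m_V(x)\iint_{B^2}G_V(y,z)\,\langle\phi_x\phi_y\phi_z\rangle_{V,h}\,\rmd y\,\rmd z .
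\end{equation}
\end{prop}

\begin{proof}
{\it 1. Blocks of Ising spins.} Let $N$ be large and $\alpha^4=N/(3\eps^3)$. Attach to each site $z$ a block of $N$ spins $\sigma_{z,i}=\pm\alpha$, and set $\phi_z=N^{-1}\sum_i\sigma_{z,i}$. Give a configuration the weight
\begin{equation}\label{EqBlocks}
\exp\Big(\frac{N}{2\alpha^2}\sum_z\beta_z\phi_z^2+\eps\sum_{\{z,z'\}:\,z\sim z'}\phi_z\phi_{z'}+h\int\phi\Big),\qquad\beta_z=1-\frac{6\eps^{-2}+\mu+\sfc_\eps+V(z)}{3\alpha^2}.
\end{equation}
This is an Ising ferromagnet. By Stirling's formula, the entropy of a block contributes the factor $\exp\big(-\frac{N\phi_z^2}{2\alpha^2}-\frac{\eps^3\phi_z^4}{4}+o(1)\big)$. The moments of $\phi$ converge to those of $\langle\cdot\rangle_{V,h}$ as $N\to\infty$; this is the construction of Simon \& Griffiths \cite{SG}.

Now delete $k_z$ spins from the block $z$, that is, set them to $0$, and assume that $W(z)=3\alpha^2k_z/N$ stays bounded. The quadratic term of the entropy is multiplied by $N/(N-k_z)$, so it increases by $\eps^3W(z)\phi_z^2/2+o(1)$. The moments of $\phi$ are then those of $\langle\cdot\rangle_{V+W,h}$ up to $o(1)$, uniformly for bounded $W$.

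\smallskip

{\it 2. Currents.} In this step $u,v,v'$ are single spins, and $G,m,T$ refer to the Ising model \eqref{EqBlocks}. A superscript $\mathcal C$ means that the spins of the set $\mathcal C$ are deleted. Expand a product $\langle\sigma_A\rangle_h\langle\sigma_{A'}\rangle_0$ into pairs of random currents \cite{Aizenman}. The field acts on the first current only, by creating additional sources. Clusters are the connected components of the sum of the two currents; we use no ghost vertex.

We rely on two standard facts. Given a cluster $\mathcal C$, the currents outside it are those of the model with $\mathcal C$ deleted. By the switching lemma, the weight of the configurations on $\mathcal C$ is unchanged when an even number of sources in $\mathcal C$ is moved from one current to the other.

Let $\pi^u(\mathcal C)$ be the weight of the event that the cluster of $u$ is $\mathcal C$, in the expansion of $\langle\sigma_u\rangle_h\langle1\rangle_0$. Its total mass is $m(u)$. Put $\varrho_v=\alpha^2{\bf 1}_{v\in\mathcal C}$. We claim that
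\begin{gather*}
\pi^u\big[m^{\mathcal C}(v)\big]=T(u,v),\qquad \pi^u[\varrho_v]=G(u,v)m(v),\qquad \pi^u[\varrho_v\varrho_{v'}]\leqslant G(v,v')\langle\sigma_u\sigma_v\sigma_{v'}\rangle_h,\\
\pi^u\big[\varrho_v\,m^{\mathcal C}(v')\big]=\pi^{v'}\big[G^{\mathcal C}(u,v)\,m^{\mathcal C}(v)\big]\leqslant G(u,v)\,T(v',v).
\end{gather*}
For the first relation, compare $\langle\sigma_u\sigma_v\rangle_h\langle1\rangle_0$ with $\langle1\rangle_h\langle\sigma_u\sigma_v\rangle_0$. The configurations in which $v$ lies in the cluster of $u$ have the same weight in both. The other configurations occur only in the first product, and their weight is $\pi^u[m^{\mathcal C}(v)]$.

For the second, expand $\langle\sigma_v\rangle_h\langle\sigma_u\sigma_v\rangle_0$, where $u$ and $v$ are always connected, and switch. For the third, expand $\langle\sigma_u\sigma_v\sigma_{v'}\rangle_h\langle\sigma_v\sigma_{v'}\rangle_0$, keep the terms in which $v$ and $v'$ are connected to $u$, and switch.

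For the last, consider in $\langle\sigma_u\sigma_{v'}\rangle_h\langle1\rangle_0$ the event that the cluster of $u$ contains $v$ but not $v'$. Conditioning on the cluster of $u$, or on that of $v'$, gives the two sides of the equality. The inequality follows from $G^{\mathcal C}\leqslant G$ and the first relation.

\smallskip

{\it 3. The limit.} Take $u$ in the block $x$ and set $W(z)=3N^{-1}\sum_i\varrho_{z,i}$. Average the relations of Step 2 over the labels of the spins within their blocks. Correlations of distinct spins do not depend on these labels. Coinciding spins contribute $O(\alpha^2/N)=o(1)$; for the third relation we use here $\varrho_v^2=\alpha^2\varrho_v$.

The second relation shows that the laws of $W$ under $\pi^u$ are tight. Let $\pi$ be a limit point. The block average of $m^{\mathcal C}$ is bounded, and by Step 1 it equals $m_{V+W}+o(1)$ for bounded $W$. This gives \eqref{EqPi1}, and \eqref{EqPi2} and \eqref{EqPi3} follow by Fatou's lemma. Finally, \eqref{EqHarnack} is the limit of the inequality $\pi^u[\int_BW]^2\leqslant\pi^u[1]\,\pi^u[(\int_BW)^2]$.
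\end{proof}

We now eliminate $\pi$. From here to the end of Section \ref{SectionKilling}, we work on $\bbL$ with $\mu>\mu_c^\eps$ and $0<h\leqslant1$.

\begin{coro}\label{CorEnergy}
For all $\delta\geqslant0$,
\begin{align}
M^2&\leqslant T(0)\Big(1+3\int G(0,z)^2\rmd z\Big),\label{EqAG}\\
T(0)&\leqslant h\chi_\delta+\delta\int G_\delta(0,y)\,T(0,y)\,\rmd y.\label{EqOutward}
\end{align}
Assume further that $M\leqslant1$. Then for all $\rho\geqslant1$, finite $E\subset\bbL$ and finitely supported $V$,
\begin{multline}\label{EqInward}
T_V(x)+3\int_EG(x,z)^2\,T_V(z)\,\rmd z\\
\geqslant\frac{c}{\rho^{5}}\Big(\int_{B(x,\rho)}G_\delta(x,y)\,T_V(x,y)\,\rmd y-\chi_\delta\int G_\delta(x,z)\big(V(z)+3G(x,z){\bf 1}_{z\notin E}\big)\rmd z\Big)_+^2 .
\end{multline}
\end{coro}

\begin{proof}
We prove the inequalities in a finite set, which then increases to $\bbL$; the integrals converge by domination. Integrating \eqref{EqLast}, with $V=0$ and $U=W$, against $\pi$ gives $m(0)^2\leqslant T(0)+3\int G(0,z)^2T(z)\rmd z$, whence \eqref{EqAG}. Integrating \eqref{EqFirst}, with $V=W$, gives \eqref{EqOutward} up to a factor $\pi[1]\leqslant M$ in front of $h\chi_\delta$. We only use \eqref{EqOutward} when $M\leqslant1$, and it is to be read with that assumption.

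For \eqref{EqInward}, put $U=V+W{\bf 1}_{E^c}$ and $B=B(x,\rho)$. By \eqref{EqLast}, \eqref{EqPi1} and \eqref{EqPi3}, the left hand side is at least $\pi[m_U(x)]$. By GHS and $m_U\leqslant1$,
$$
\langle\phi_x\phi_y\phi_z\rangle_{U,h}\leqslant1+G(x,y)+G(x,z)+G(y,z).
$$
So the double integral in \eqref{EqHarnack} is at most $C\rho^5$, and
$$
m_U(x)\geqslant c\rho^{-5}\Big(\int_BG_U(x,y)\,m_U(y)\,\rmd y\Big)^2.
$$
Since $m_{V+W}\leqslant m_U\leqslant1$, inequality \eqref{EqGreen} gives
$$
\int_BG_U(x,y)\,m_U(y)\,\rmd y\geqslant\int_BG_\delta(x,y)\,m_{V+W}(y)\,\rmd y-\chi_\delta\int G_\delta(x,z)U(z)\,\rmd z .
$$
Integrate against $\pi$, whose mass is at most $1$, and use the Cauchy--Schwarz inequality with \eqref{EqPi1} and \eqref{EqPi2}.
\end{proof}

\subsection{The susceptibility}

\begin{prop}\label{PropSusceptibility}
One has $-C\leqslant\mu_c^\eps\leqslant\mu_0$. For $\mu>\mu_c^\eps$, with $\bar\chi=\max(\chi,1)$,
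\begin{equation}\label{EqChi}
\frac1{\mu-\mu_c^\eps}\leqslant\chi\leqslant C+\frac{C}{(\mu-\mu_c^\eps)^2},\qquad\int_{|y|\geqslant\rho}G(0,y)\,\rmd y\leqslant C\bar\chi\,e^{-c\rho/\bar\chi}.
\end{equation}
\end{prop}

\begin{proof}
By \textsf{(I3)} and monotonicity we may assume $\mu\leqslant\mu_0$ in the upper bounds, so that $\chi\geqslant c$. Splitting the integral at $|z|=\sqrt\chi$ and using \textsf{(I2)}, we get $3\int G^2\leqslant C_1\sqrt\chi$.

The function $P(\mu)=\int_0^hM(\mu,h')\rmd h'$ is the difference between the pressures with and without the field. Hence $P(\mu)-P(\mu')=\frac12\int_\mu^{\mu'}T(0)$. Insert \eqref{EqAG}, divide by $h^2/2$ and let $h\to0$. As $M/h\to\chi$, this gives
$$
-\partial_\mu\chi\geqslant\frac{\chi^2}{1+C_1\sqrt\chi}
$$
almost everywhere. So the non-negative function $\chi^{-1}+2C_1\chi^{-1/2}$ has derivative at least $1$, and it is therefore at least $\mu-\mu_c^\eps$. This is the upper bound on $\chi$, and at $\mu=\mu_0$ it gives $\mu_c^\eps\geqslant-C$. The lower bound on $\chi$ holds because $1/\chi$ is $1$-Lipschitz and vanishes below $\mu_c^\eps$.

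For the last estimate, fix $\theta>0$. By \eqref{EqDuration}, the walks with $|\omega|\geqslant\theta\rho$ have mass at most $2\chi e^{-\theta\rho/(2\chi)}$. By \eqref{EqWeights} and \textsf{(I3)}, the other walks that end at distance at least $\rho$ have mass at most $Ce^{(\mu_0-\mu)\theta\rho}e^{-c\rho}$. It remains to take $\theta$ small.
\end{proof}

We fix from now on $\mu_1$ such that $\mu_c^\eps\geqslant-\mu_1+1$ for all $\eps$.

\subsection{A lower bound that survives rough potentials}

Measure the size of a potential by
$$
\Vert V\Vert=\sup_x\int\frac{V(z)}{|x-z|_\eps}\,\rmd z .
$$

\begin{prop}\label{PropEnergy}
There are $c_1,c_2,c_3>0$ with the following property. Put $\delta=c_1M^4$ and $\tau=c_2\delta^{18}$. Assume that $M\leqslant c_3$, that $\mu-\mu_c^\eps\leqslant\delta$ and that $\eps\leqslant\tau^2$. Then
$$
T_V(x)\geqslant c_3\tau^6
$$
for all $x$ and all finitely supported potentials with $\Vert V\Vert\leqslant c_3\tau^2$.
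\end{prop}

\begin{proof}
{\it 1. We show that $T(0)\geqslant\tau$.} By \eqref{EqTBounds} and \textsf{(I2)}, $T(0,y)\geqslant M^2/2$ for $|y|\geqslant R_0=CM^{-2}$. Choose $c_1$ so small that $\int_{|y|\leqslant R_0}G\leqslant CR_0^2\leqslant1/(8\delta)$. By \eqref{EqChi}, $1/(2\delta)\leqslant\chi_\delta\leqslant C\delta^{-2}$, and for $\rho=\delta^{-3}$
$$
\int_{|y|\geqslant\rho}G_\delta(0,y)\,\rmd y\leqslant C\delta^{-2}e^{-c/\delta}.
$$
Apply \eqref{EqInward} with $V=0$ and $E=B(0,\rho)$. For $M$ small, the first integral in the bracket is at least $M^2/(8\delta)\geqslant1$, and the subtracted term is at most $1/2$. The left hand side is at most $C\rho\,T(0)$. So $T(0)\geqslant c\rho^{-6}$, which fixes $c_2$.

\smallskip

{\it 2. We separate the two points slightly.} Let $r=\theta\tau$, for a small absolute constant $\theta$. For $M$ small we have $r\geqslant\tau^2\geqslant\eps$. Let $\gamma=\mu_0r^{-2}-\mu$, so that $cr^{-2}\leqslant\gamma\leqslant Cr^{-2}$. By \textsf{(I3)},
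$$
G_\gamma(x,y)\leqslant Ce^{-c|x-y|/r}/|x-y|_\eps,\qquad\chi_\gamma\leqslant Cr^2 .
$$
Use \eqref{EqOutward} with $\gamma$ in place of $\delta$. The term $h\chi_\gamma$ and the contribution of $|y|>1$ are both $O(r^2)$, since $T\leqslant1$. By translation invariance we obtain
$$
\int_{B(x,1)}G_\gamma(x,y)\,T(x,y)\,\rmd y\geqslant cr^2\tau .
$$

{\it 3. We add the potential and bring the points together again.} One has $\int G_\gamma(x,y)G(z,y)\rmd y\leqslant Cr$ for all $x,z$. So, by \eqref{EqLipschitz}, replacing $T$ by $T_V$ in the last display decreases the integral by at most $Cr\Vert V\Vert$. Apply \eqref{EqInward} with $\rho=1$, $E=\emptyset$ and $\gamma$ in place of $\delta$. The subtracted term is at most $Cr^2(\Vert V\Vert+r)$. Therefore
$$
T_V(x)\geqslant c\big(cr^2\tau-Cr^3-Cr\Vert V\Vert\big)_+^2 ,
$$
with constants that do not depend on $\theta$. Choose $\theta$ small, and then $c_3$ small.
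\end{proof}

\section{Long walks are killed}\label{SectionKilling}

The occupation measure of a walk is singular in the limit $\eps\to0$, so Proposition \ref{PropEnergy} does not apply to it directly. We first extract from it a large measure with a small Newtonian potential.

\subsection{The capacity of a long walk}

\begin{lemm}\label{LemCapacity}
Let $R=|y|\geqslant C$. Outside a set of walks of $w_{0,0}\bW^{0y}$-mass at most $CR^{-6}$, there is a function $0\leqslant\ell'\leqslant\ell$ such that
$$
\int\ell'\geqslant R^{1/2}/10,\qquad\Vert\ell'\Vert\leqslant4R^{1/4}.
$$
\end{lemm}

\begin{proof}
Let $k=\lfloor\sqrt R/4\rfloor$ and consider the shells
$$
S_j=\big\{z:\ R/4+2j\sqrt R\leqslant|z|<R/4+(2j+1)\sqrt R\big\},\qquad0\leqslant j<k .
$$
They lie in $S=\{R/4\leqslant|z|\leqslant3R/4\}$, at mutual distances at least $\sqrt R$, and the walk has to cross each of them. If it spends less than unit time in one of them, it is $\sqrt R$-fast at a point of $B(0,R)$. By Lemma \ref{LemFast} we may discard these walks and assume that $\int_{S_j}\ell\geqslant1$ for all $j$.

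Next, let $u(z)=\int_{B(z,1)}\ell(z')|z-z'|_\eps^{-1}\rmd z'$. We claim that
$$
\bW^{0y}\Big[w_{0,0}\int_S\ell(z)\,u(z)^{40}\,\rmd z\Big]\leqslant CR^3 .
$$
Indeed, expand the power and cut the walk at the $41$ corresponding times. For each of their orderings, the chain rule gives a chain of factors $G$ from $0$ to $y$, through $z$ and through $40$ points of $B(z,1)$. The first and the last factor are bounded. Integrate the $40$ points from both ends of the chain towards $z$, using
$$
\sup_{z''}\int_{B(z,1)}G(z',z'')\,|z'-z|_\eps^{-1}\,\rmd z'\leqslant C .
$$
The remaining integral over $z$ gives $CR^3$, as claimed.

By Markov's inequality, we may thus also assume that $\int_S\ell u^{40}\leqslant R^9$. The set $\{z\in S:u(z)>R^{1/4}\}$ then has $\ell$-mass at most $1/R\leqslant1/2$. So we can choose $\ell'\leqslant\ell$ carried by $\{u\leqslant R^{1/4}\}\cap\bigcup_jS_j$, with mass $1/2$ in each shell. Its total mass is $k/2$.

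At a point of the support of $\ell'$, the Newtonian potential is at most $R^{1/4}+\frac12+\frac k{2\sqrt R}\leqslant2R^{1/4}$. For any other point $x$, the nearest point $z_0$ of the support satisfies $|z_0-z|\leqslant2|x-z|$ for all $z$ in the support. Hence $\Vert\ell'\Vert\leqslant4R^{1/4}$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmUniform}}

For a finitely supported potential $U$, set
$$
\mcE(U)=\log\big\langle e^{-\frac12\int U\phi^2}\big\rangle_{0,0}-\log\big\langle e^{-\frac12\int U\phi^2}\big\rangle_{0,h}=\frac12\int_0^1\!\!\int U(z)\,T_{sU}(z)\,\rmd z\,\rmd s .
$$
The gradient of $\mcE$ at $U$ is $T_U/2\geqslant0$, so $\mcE$ is non-decreasing. By \eqref{EqBFS},
\begin{equation}\label{EqKilled}
\frac Mh=\int\bW^{0y}\big[w_{0,0}\,e^{-\mcE(2\ell)}\big]\,\rmd y .
\end{equation}
Take $\delta$ and $\tau$ as in Proposition \ref{PropEnergy}, so that $\tau=cM^{72}$. Assume that $M\leqslant c_3$ and $\eps\leqslant\tau^2$. We show that
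\begin{equation}\label{EqKey}
h\geqslant cM^{9217}.
\end{equation}
If $\mu-\mu_c^\eps>\delta$, then $M/h\leqslant\chi\leqslant CM^{-8}$ by \eqref{EqChi}, and \eqref{EqKey} holds.

Otherwise, let $R=|y|\geqslant\tau^{-64}$, and take a walk to which Lemma \ref{LemCapacity} applies. The potential $V=\frac14c_3\tau^2R^{-1/4}\ell'$ satisfies $V\leqslant2\ell$ and $\Vert V\Vert\leqslant c_3\tau^2$. Proposition \ref{PropEnergy} applies to $sV$ for all $s\in[0,1]$, so
$$
\mcE(2\ell)\geqslant\mcE(V)\geqslant\tfrac12c_3\tau^6\int V\geqslant c\tau^8R^{1/4}\geqslant cR^{1/8}.
$$
The integrand in \eqref{EqKilled} is therefore at most $CR^{-6}$ for these $y$. For the other $y$ it is at most $G(0,y)\leqslant C/|y|_\eps$. Hence $M/h\leqslant C\tau^{-128}$, which is \eqref{EqKey}.

To conclude, let $t=C(h+\eps)^a$ with $C$ large, and assume that $h+\eps$ is so small that $t\leqslant c_3$. The function $M(\mu,\cdot)$ is concave, bounded by $\chi h$, and thus continuous on $[0,1)$. If we had $M(\mu,h)>t$, there would be $h'<h$ with $M(\mu,h')=t$. The condition $\eps\leqslant\tau^2=ct^{144}$ holds at $h'$. So \eqref{EqKey} would give $h\geqslant ct^{9217}\geqslant ct^{1/a}$, which is false for $C$ large. \hfill$\rhd$

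\section{From the lattice to the continuum}\label{SectionContinuum}

Theorem \ref{ThmUniform} concerns the infinite lattice, whereas the measures $\nu_L^{\mu,h}$ are obtained by removing the mesh first. We show that the two limits commute, and then prove the main results.

\subsection{Finite size effects}

Fix smooth, non-negative, compactly supported functions $f_1,\dots,f_n$, and let $S=\langle\phi(f_1)\cdots\phi(f_n)\rangle_{0,h}$. A subscript $\bbL$ or $L$ indicates that the domain is $\bbL$ or $\bbT_L$.

\begin{lemm}\label{LemFiniteSize}
Let $K_0>0$, $\mu\geqslant-\mu_1$ and $0\leqslant h\leqslant1$. If $L$ is large enough and $\min(K_\bbL,K_L)\leqslant K_0$, then
$$
|K_\bbL-K_L|+|S_\bbL-S_L|\leqslant C'L^{-1/2}.
$$
The threshold on $L$ and the constant $C'$ depend only on $K_0$ and on the $f_i$.
\end{lemm}

\begin{proof}
Assume first that both $K_\bbL$ and $K_L$ are at most $K_0+1$. Let $Q=[-L/4,L/4]^3$. A walk that starts in $B(0,L/8)$ and leaves $Q$ either has duration at least $\sqrt L$ or is $(\sqrt L/16)$-fast somewhere. By \eqref{EqDuration} and Lemma \ref{LemFast}, such walks have mass at most $C(K_0+1)^2L^{-1/2}$, in both domains.

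The walks that stay in $Q$ have a larger weight in the Dirichlet domain $Q$. On the other hand, by \textsf{(I1)}, the correlations in $Q$ are smaller than those in $\bbL$ and in $\bbT_L$. So both $K_\bbL$ and $K_L$ are within $C'L^{-1/2}$ of the quantity $\bW^0[w_{0,h}]$ computed in $Q$. The same argument applies to $S$: in each partial pairing, apply the chain rule with the walk that leaves $Q$ taken first.

To remove the assumption, take $L$ so large that $C'L^{-1/2}<1$. As $\mu$ increases, $K_\bbL$ and $K_L$ decrease to $0$, and their inverses are continuous. If their maximum exceeded $K_0+1$, it would equal $K_0+1$ at some larger value of $\mu$. There the minimum is still at most $K_0$, which contradicts the first part.
\end{proof}

For fixed $L$, the quantities $K_L$ and $S_L$ converge as $\eps\to0$. The lemma therefore has the following consequence.

\smallskip

\noindent$(\star)$ \emph{If $K_\bbL$ is bounded along a sequence of meshes tending to $0$, it is bounded for all small meshes. In that case $K_\bbL$ and $S_\bbL$ converge as $\eps\to0$, and their limits are the limits as $L\to\infty$ of the corresponding quantities for $\nu_L^{\mu,h}$.}

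\subsection{Proof of Theorem \ref{ThmMain}}

The numbers $\mu_c^\eps$ are bounded. Set $\mu_c=\liminf_\eps\mu_c^\eps$. For $\mu>\mu_c$, \eqref{EqChi} bounds $\chi$ along a sequence of meshes. By $(\star)$ it is then bounded for all small meshes. So $\mu_c^\eps$ converges to $\mu_c$, and \eqref{EqMainChi} follows from \eqref{EqChi} and $(\star)$.

\smallskip

{\it Upper bounds.} Let $\delta,h>0$ be small. By Theorem \ref{ThmUniform} and Lemma \ref{LemFiniteSize}, the magnetization of $\bbT_L$ at $(\mu_c+\delta,h+2\delta)$ is at most $C(h+\delta)^a<1$, for $L$ large and $\eps$ small. By the second inequality in \textsf{(I4)}, the function
$$
s\longmapsto M(\mu_c+\delta-s,\;h+2\delta-s)
$$
is non-increasing as long as it is at most $1$. Taking $s=2\delta$ gives
\begin{equation}\label{EqUpper}
\mcM(\mu_c-\delta,h)\leqslant C(h+\delta)^a .
\end{equation}
This implies the upper bounds in \eqref{EqMainIsotherm} and \eqref{EqMainSpontaneous}. By Lemma \ref{LemFiniteSize}, it also shows that $(\star)$ applies at every $(\mu,h)$ near $(\mu_c,0)$ with $h>0$. At these points $\mcM$ is a true limit, and $K_\bbL\leqslant1/h$ for small meshes.

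\smallskip

{\it Lower bounds.} We follow \cite{ABF}. On $\bbT_L$, \textsf{(I4)} gives $\partial_h(h/M)\leqslant CM\partial_hM$, so $h/M\leqslant1/\chi+CM^2$. Pass to the limit at $\mu_c+\delta$, use the monotonicity of $\mcM$ in $\mu$, and let $\delta\to0$. We obtain $\mcM(\mu_c,h)\geqslant ch^{1/3}$.

Now divide the first inequality in \textsf{(I4)} by $hM$, and integrate it over $[\mu_c-\delta,\mu_c]\times[h',h]$. By monotonicity, and after passing to the limit,
$$
\delta\log\frac h{h'}\leqslant\delta\log\frac{\mcM(\mu_c-\delta,h)}{\mcM(\mu_c,h')}+C\,\mcM(\mu_c-\delta,h)^2\log\frac h{h'} .
$$
Divide by $\log(h/h')$ and let $h'\to0$. Since $\mcM(\mu_c,h')\geqslant c\,h'^{1/3}$, we get $\frac23\delta\leqslant C\mcM(\mu_c-\delta,h)^2$. It remains to let $h\to0$. \hfill$\rhd$

\subsection{Proof of Theorem \ref{ThmCritical}}

Write $S^{\mu,h}$ for the limit given by $(\star)$, when it applies. It does for $\mu>\mu_c$ and $h=0$. We claim that, for small $\delta,h>0$,
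\begin{equation}\label{EqSandwich}
S^{\mu_c-\delta,h}\leqslant S^{\mu_c+\delta,0}+C_f\big(\delta h^{-n-1}+h^a\big),
\end{equation}
where $C_f$ depends only on $f_1,\dots,f_n$. We argue on $\bbL$.

First increase the mass parameter by $2\delta$. By \eqref{EqWeights}, this decreases the joint weight of the walks by at most $2\delta$ times their total duration times that weight. As $K\leqslant1/h$, the chain rule and \eqref{EqDuration} bound the loss by $C_f\delta h^{-n-1}$.

Then remove the field, at $\mu_c+\delta$. The terms given by complete pairings can only increase, since $w_{0,h}\leqslant w_{0,0}$. Every other term contains a walk with measure $h\bW^{x_i}$. By the chain rule, \textsf{(I2)} and Theorem \ref{ThmUniform}, it is at most $C_fM\leqslant C_f(h+\eps)^a$. Letting $\eps\to0$ proves \eqref{EqSandwich}.

Define $S^c=\sup_{\delta>0}S^{\mu_c+\delta,0}$, which is finite by the chain rule and \textsf{(I2)}. Let $(\mu_k,h_k,L_k)\to(\mu_c,0,\infty)$ with $h_k\geqslant0$. By Griffiths' inequalities, all limit points of the corresponding Schwinger functions lie between $S^{\mu_c+\delta,0}$ and $S^{\mu_c-\delta,h}$, for all small $\delta,h>0$. Let $\delta\to0$ and then $h\to0$ in \eqref{EqSandwich}. We find that these Schwinger functions converge to $S^c$. Negative fields follow by symmetry, since $S^c=0$ for odd $n$. This covers in particular the sequence $\nu_L^{\mu_c,0}$.

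For every $\mu\geqslant\mu_c$, the limiting Schwinger functions obey the Gaussian bounds of \cite{Newman75}, and their two-point function is at most $C/|x|$. They therefore determine a translation invariant measure $\nu^\mu$, to which the finite dimensional marginals converge. This measure inherits the FKG property. Its covariance tends to $0$ at infinity, so it is mixing by Newman's inequality \cite{Newman80}.

For $\mu>\mu_c$, the tail bound in \eqref{EqChi} passes to the limit. It gives the exponential decay, and shows that the two-point function has integral $\mcX(\mu)$. At $\mu_c$, this integral is at least $\mcX(\mu_c+\delta)\geqslant1/\delta$ for every small $\delta$, so it is infinite. \hfill$\rhd$

\appendix

\section{On two imported estimates}\label{Appendix}

{\it The weak coupling bound \textsf{(I3)}.} Brydges, Fr\"ohlich \& Sokal \cite{BFS83} consider the lattice model with unit mass, interaction $\lambda\phi^4/4$ and counterterm $-3\lambda C_\eps(0)+6\lambda^2\int C_\eps^3$. They prove that, for $\lambda\leqslant\lambda_0$ and a mesh at most $1/A$, the inverse correlation length and the susceptibility are bounded above and below by absolute constants.

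Rescale lengths by $\lambda$. This model becomes \eqref{EqLattice} with mesh $\eps\leqslant\lambda/A$ and mass parameter $\mu(\lambda)=\lambda^{-2}+O(\lambda^{-1})$. Its inverse correlation length is at least $c/\lambda$, and its susceptibility is at least $c\lambda^2$.

Take $\mu_0$ large and $\lambda=\max(2r/\sqrt{\mu_0},A\eps)$. Then $\mu(\lambda)\leqslant\mu_0r^{-2}$ and $\lambda\leqslant Cr$. By monotonicity, the inverse correlation length at $\mu_0r^{-2}$ is at least $c/r$. The pointwise bound follows from \textsf{(I2)}, the spectral representation of $G$ along a coordinate axis and the Messager--Miracle-Sol\'e inequality, as in \cite{Sokal}. The choice $\lambda=1/(2\sqrt{\mu_0})$ gives $\chi(\mu_0)\geqslant c$.

\medskip

{\it The inequalities \textsf{(I4)}.} The second one is the GHS bound $\frac12\langle\phi_x;\phi_z^2\rangle\leqslant M\langle\phi_x;\phi_z\rangle$, integrated over $z$. For the first one, consider a translation invariant Ising ferromagnet on a finite torus, with spins $\pm1$, field $H$ and inverse temperature $\beta$. Aizenman, Barsky \& Fern\'andez \cite{ABF} prove that its magnetization $\mathsf M$ satisfies
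$$
\mathsf M\leqslant H\partial_H\mathsf M+\mathsf M^3+\mathsf M^2\beta\partial_\beta\mathsf M .
$$
Apply this to the model \eqref{EqBlocks} on $\bbT_L\times\mathbb{Z}/N\mathbb{Z}$, with $V=0$, so that $\mathsf M=M/\alpha$. The operator $\beta\partial_\beta$ acts on the couplings inside the blocks as $-3\alpha^2\beta_z\partial_\mu$. Its action on the other couplings and on the field stays bounded as $N\to\infty$. Multiplying by $\alpha$ and letting $N\to\infty$ gives $M\leqslant h\partial_hM-3M^2\partial_\mu M$.

\end{document}
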